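\documentclass[a4paper,10pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\N}{\mathbf N}
\newcommand{\V}{\mathbf V}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cI}{\mathcal I}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\sR}{\mathsf R}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Log}{Log}

\begin{document}
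\title{The 3D Yang--Mills--Higgs measure\\ and its first order phase transition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the three-dimensional lattice Yang--Mills--Higgs model with a compact connected structure group, an irreducible Higgs representation and a quartic potential. For all values of the couplings and after a mass renormalisation, its block averaged fields on a torus converge in total variation as the lattice spacing vanishes, with tail bounds that are uniform in the volume. When the quartic coupling is small compared to the gauge coupling, we show that the continuum theory has two coexisting phases. This is the fluctuation-induced first order transition predicted in the 1970s.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This article constructs the measure on connections $A$ and Higgs fields $\Phi$ in three dimensions whose density is formally
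\begin{equation}\label{e:formal}
\exp\Big(-\int \frac1{2e^2}|F_A|^2+\frac12|D_A\Phi|^2+\lambda|\Phi|^4+m_0|\Phi|^2\Big)\;,
\end{equation}
and shows that it has a first order phase transition when $\lambda/e^2$ is small.

Our starting point is the work of Hairer and Zhao \cite{HZ25} on uniform in time bounds for the singular 2D Navier--Stokes equations. They use these equations as a testing ground for gauge theories, which also lack strong damping, with the construction of three-dimensional gauge measures as the eventual goal. We pursue that goal directly, for the model \eqref{e:formal} whose Langevin dynamic was built locally in time in \cite{CCHS24}. We do not use the dynamic. Our a priori bound comes from reflection positivity instead.

We work in the following setting.

\begin{assumption}
$G$ is a compact connected Lie group, with an invariant inner product on its Lie algebra $\fg$, and $\V$ is a real irreducible orthogonal representation of $G$. The plaquette action $s$ is a smooth class function on $G$, positive away from the identity, with $s(U^{-1})=s(U)$ and $s(e^X)=\frac12|X|^2+O(|X|^3)$.
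\end{assumption}

This covers Wilson's action for the Ginzburg--Landau model ($U(1)$ acting on $\mathbf C$), the high temperature electroweak theory ($SU(2)\times U(1)$ acting on $\mathbf C^2$), and simple groups with an adjoint Higgs field. Setting $\varphi=e\Phi$ and measuring lengths in units of $\lambda/e^4$ leaves the single coupling $\alpha=\lambda/e^2$. On a torus $\Lambda$ with lattice spacing $\eps$, a configuration $u=(U,\varphi)$ consists of $U_{xx'}=U_{x'x}^{-1}\in G$ on edges and $\varphi_x\in\V$ on sites. Its action is
\begin{equation}\label{e:action}
S(u)=\frac1{\alpha\eps}\sum_P s(U_P)+\frac{\eps}{2\alpha}\sum_{xx'}|U_{xx'}\varphi_{x'}-\varphi_x|^2+\eps^3\sum_x\big(|\varphi_x|^4+M|\varphi_x|^2\big)\;,
\end{equation}
where $U_P$ is the holonomy around the plaquette $P$. We write $\PP_{\eps,\Lambda,M}=Z_\Lambda^{-1}e^{-S}du$, with $du$ a product of Haar and Lebesgue measures.

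Let us recall what is known. In two dimensions, the Abelian Higgs model was constructed in the series of papers starting with \cite{BFS79}, and its dynamic was shown to be global in \cite{BC24}. The non-Abelian Yang--Mills--Higgs measure on the two-dimensional torus was obtained only recently, by Bringmann, Cao, Hairer and Zhao \cite{BCHZ26}. In three dimensions, Gross \cite{Gro83} treated the pure $U(1)$ theory. For the Abelian Higgs model with a non-compact gauge field, Balaban \cite{Bal82} proved ultraviolet stability and King \cite{Kin86} proved convergence. For non-Abelian groups, the closest earlier result is Balaban's ultraviolet stability of the pure gauge theory \cite{Bal85b}, which bounds the effective densities but does not show that they converge. Candidate state spaces were introduced in \cite{CC24,CCHS24}. We know of no earlier construction of \eqref{e:formal} for a non-Abelian group.

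The potential in \eqref{e:formal} suggests that the Higgs field switches on continuously as $m_0$ decreases. Following Coleman and Weinberg \cite{CW73}, it was predicted by Halperin, Lubensky and Ma \cite{HLM74} for superconductors, and by Kirzhnits and Linde \cite{KL76} for gauge theories at high temperature, that fluctuations of $A$ generate a term $-|\Phi|^3$ which makes the transition discontinuous. Simulations \cite{KLRS96} indicate that for $SU(2)$ the transition disappears at larger $\alpha$, so some smallness should be necessary. We are not aware of a proof of this prediction for any continuum theory.

There are three main difficulties. The renormalisation group is perturbative only where the fields are small, and the remaining regions take up much of the work in \cite{Bal82,Bal85b}. The mass has to be tuned, while the Higgs field is confined only by a quartic term that is very weak at small scales. Finally, one of the two phases is expected to be strongly coupled at large distances, so that no expansion describes it.

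Our main new ingredient is a way of never integrating over large fields. Reflection positivity bounds the probability of a large field at scale $\ell$, in any volume, by its probability on a torus only slightly larger than $\ell$. On that torus, large fields at finer scales are absent by induction. What remains is a small field analysis, which becomes short if one takes steps of growing size and uses the right normalisation for the Higgs field. The same reduction to a small torus then gives the phase transition.

The block averages, the axial gauges and the expansion around a constrained minimiser are taken from Balaban \cite{Bal84,Bal85a,Bal85b}. Growing steps are familiar from multiscale analysis \cite{FS83}. The use of reflection positivity to control fluctuations of a quantum field goes back to \cite{GJS75,FILS78}, and its use for first order transitions to \cite{KS82}.

\subsection{Main results}

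Call a number \emph{triadic} if it is an integer power of $3$. All lattice spacings are triadic, and the sides of all tori are even multiples of a triadic number. Let $\Gamma_{xx'}$ be the lattice path from $x$ to $x'$ that moves first in direction $1$, then $2$, then $3$, and let $[x,x']$ be a straight path. Fix a smooth, conjugation equivariant map $\Log\colon G\to\fg$ with $\Log U^{-1}=-\Log U$ that inverts $\exp$ near the identity.

Given $u$ on $\ell\Z^3$, its \emph{block average} $\bar u$ on $3\ell\Z^3$ is defined by
\begin{equation}\label{e:block}
\bar\varphi_X=\frac1{27}\sum_x U(\Gamma_{Xx})\varphi_x\;,\qquad
\bar U_{XX'}=\exp\Big(\frac1{27}\sum_x\Log\big(U_xU_X^{-1}\big)\Big)U_X\;.
\end{equation}
Here $x$ runs over the $27$ sites nearest to $X$, and $U_x=U(\Gamma_{Xx})U([x,x'])U(\Gamma_{X'x'})^{-1}$ with $x'=x+X'-X$. This map commutes with gauge transformations, coordinate reflections and $\varphi\mapsto-\varphi$. Iterating it from $u^\eps=u$ gives fields $u^\ell=(U^\ell,\varphi^\ell)$ for all triadic $\ell\ge\eps$. We write $|U|$ for the distance from $U\in G$ to the identity.

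\begin{thm}\label{thm:main}
For every $\alpha>0$ there are numbers $M_\eps$ with the following property. For every torus $\Lambda$, every $m\in\R$ and every triadic $\ell$ dividing the sides of $\Lambda$, the law of $u^\ell$ under $\PP_{\eps,\Lambda,M_\eps+m}$ converges in total variation as $\eps\to0$, locally uniformly in $m$. The limits are the marginals of a probability measure $\nu_{\Lambda,m}$ on sequences $(u^\ell)_\ell$ related by \eqref{e:block}.

Moreover, there is $c>0$ such that, for $\ell$ small enough (locally uniformly in $m$) and all tori with even integer sides,
\begin{equation}\label{e:tail}
\nu_{\Lambda,m}\Big(|U^\ell_P|>\ell^{0.49}\ \text{ or }\ |U^\ell_{xx'}\varphi^\ell_{x'}-\varphi^\ell_x|>\ell^{-0.51}\ \text{ or }\ |\varphi_x^\ell|>\ell^{-0.76}\Big)\le\exp(-\ell^{-c})\;.
\end{equation}
\end{thm}

\begin{rmk}
In particular, Wilson loops and Higgs strings of the averaged fields converge jointly in law. The limit is not degenerate: along a sequence $\ell\to0$, the law of $u^\ell$ is close in total variation to a measure with density given by \eqref{e:ansatz}. To leading order this action is a covariant Gaussian action plus the quartic potential, with the original couplings.
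\end{rmk}

\begin{rmk}\label{rmk:infinite}
For $\tilde\ell<\ell$, the value $|\varphi^\ell_x|$ is at most the maximum of $|\varphi^{\tilde\ell}|$ over the block of $x$. Hence \eqref{e:tail} makes the measures $\nu_{\Lambda,m}$ tight as $\Lambda\uparrow\R^3$. Since \eqref{e:block} is continuous, every limit point is a measure of the same kind on $\R^3$, and it satisfies \eqref{e:tail}.
\end{rmk}

For $\varphi\in\V$ let $\sR_\varphi\colon\fg\to\V$ be the map $X\mapsto X\varphi$, and set
\[
c_\star=\frac1{6\pi}\max_{|\varphi|=1}\tr\,(\sR_\varphi^*\sR_\varphi)^{3/2}\;.
\]
This is positive unless $G$ acts trivially. Call a site $x\in\ell\Z^3$ \emph{low} if $|\varphi^\ell_x|\le c_\star/8$ and \emph{high} if $|\varphi_x^\ell|\ge3c_\star/8$. Both events are gauge invariant.

\begin{thm}\label{thm:transition}
Suppose that $c_\star>0$ and let $\theta\in(0,\frac1{10})$. For every sufficiently small $\alpha$ there are triadic numbers $\ell<1<K$ and masses $m_-<m_+$ such that the following holds on all cubic tori with side in $2K\N$, for all $x,x'\in\ell\Z^3$.
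\begin{enumerate}
\item For every $m\in[m_-,m_+]$, one has $\nu_{\Lambda,m}(x,x'\text{ are both low or both high})\ge1-\theta$.
\item One has $\nu_{\Lambda,m_-}(x\text{ is high})\ge1-\theta$ and $\nu_{\Lambda,m_+}(x\text{ is low})\ge1-\theta$.
\end{enumerate}
Consequently there are $\Lambda_n\uparrow\R^3$ and a convergent sequence $m_n$ such that $\nu_{\Lambda_n,m_n}$ converges to a measure that satisfies (1) and gives probability at least $\frac12-\theta$ to each of the two types. This measure is invariant, but not ergodic, under translations by $\ell\Z^3$.
\end{thm}

\begin{rmk}
The counterterm $M_\eps$ is defined implicitly, and we do not verify its expected form $c_1/\eps+c_2\log\eps$. We also do not prove rotation invariance, a mass gap, or invariance of $\nu_{\Lambda,m}$ under the dynamic of \cite{CCHS24}.
\end{rmk}

\subsection{Notations}

At scale $\ell$ we identify $\ell\Z^3$ with $\Z^3$ and measure distances in the supremum norm. We fix small exponents $0<\sigma\ll\eta<\frac1{200}$ and set
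\[
g=(\alpha\ell)^{1/2}\;,\quad \delta=\ell^{1/4}\;,\quad p=\ell^{-\eta}\;,\quad R=p^{1/20}\;,\quad \phi=(\ell/\alpha)^{1/2}\varphi\;,\quad y=\ell^{3/4}\varphi\;.
\]
The Lebesgue measures in $du$ are taken in the variables $y$. We will constantly use
\begin{equation}\label{e:relations}
g=\alpha^{1/2}\delta^2\;,\qquad g\phi=\delta y\;,\qquad y=\alpha^{1/2}\delta\phi\;.
\end{equation}
Let $|u|_x$ be the maximum of $|y_x|$, of $g^{-1}|U_P|$ over plaquettes $P\ni x$, and of $|U_{xx'}\phi_{x'}-\phi_x|$ over neighbours $x'$. A configuration is \emph{good} if $|u|_x\le p$ for all $x$. Primed quantities refer to a coarser scale $\ell'=L\ell$, where always $L\le\ell^{-3\sigma}$.

Until Section~\ref{sec:transition}, constants $C,c$, including exponents, depend only on $G$, $\V$, $s$ and an upper bound for $\alpha$. For the finitely many exponents $C$ that occur, we choose first $\eta$ and then $\sigma$ so small that
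\[
p^C\le\delta^{-1/4}\;,\qquad L^C\le R^{1/10}\;.
\]
A scale is \emph{small} if $\log(1/\alpha)\le R$ and $\ell$ is below a threshold depending on all these choices. Only small scales are considered, so $|\log g|\le CR$.

A quantity is \emph{tiny} if it is $O(\ell^n)$ for every $n$. A function of variables that are bounded by a fixed power of $p$ is $\cO(\delta)$ if it is bounded by $\delta p^C$, together with its derivatives up to order four. A torus is \emph{moderate} at scale $\ell$ if its sides are multiples of $\ell$ larger than $10R\ell$ and its volume satisfies $|\Lambda|\le1/\ell$. Finally, $\chi$ is a smooth cutoff that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$.

\subsubsection*{Organisation of the article}

Section~\ref{sec:prelim} introduces the ansatz for the effective action and states the renormalisation step, which is proved in Section~\ref{sec:step}. Section~\ref{sec:uniform} tunes the mass, bounds the large fields and proves Theorem~\ref{thm:main}. Section~\ref{sec:transition} proves Theorem~\ref{thm:transition}.

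\section{Preliminaries and strategies}\label{sec:prelim}

\subsection{Preliminaries}

A \emph{linear field} on $\Z^3$ is a pair $b=(a,\psi)$ of a $\fg$-valued lattice one-form and a $\V$-valued function. Its field strength $db=(da,d\psi)$ lives on plaquettes and edges, both of which we denote by $P$. For triadic $N\ge1$, let $\square_X$ be the block of $N^3$ sites centred at $NX$, and define $Q_Nb$ by
\[
Q_Na(X,X+e_\nu)=N^{-7/2}\sum_{x\in\square_X}a([x,x+Ne_\nu])\;,\qquad Q_N\psi(X)=N^{-5/2}\sum_{x\in\square_X}\psi(x)\;.
\]
Then $Q_{NL}=Q_LQ_N$. By Stokes' formula, $dQ_Nb$ is a local average of $db$, which we denote by $Q_Ndb$. Write $\|\cdot\|$ for the $\ell^2$ norm. Let $\|f\|_X^2$ be the sum of the $|f_P|^2$, each weighted by the fraction of the vertices of $P$ that lie in $\square_X$. The size of the block will be clear from the lattice to which $X$ belongs. Jensen's inequality gives
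\begin{equation}\label{e:jensen}
\|Q_Nf\|\le\|f\|\;,\qquad |(Q_Nf)_P|^2\le\sum_{X\in P}\|f\|_X^2\;.
\end{equation}
The next lemma is a version of the linear theory of \cite{Bal84}.

\begin{lem}\label{le:linear}
For $b\in\ell^2$, the minimum of $\|dB\|$ over all $B\in\ell^2$ with $Q_NB=b$ is attained, and $\cM_Nb:=dB$ is unique. The map $\cM_N$ extends to fields of polynomial growth and, uniformly in $N$,
\begin{equation}\label{e:decay}
\|\cM_Nb\|_X\le C\sum_Pe^{-c|P-X|}|db_P|\;.
\end{equation}
The forms $q_N(b)=\frac12\|\cM_Nb\|_0^2$ satisfy $|q_N(b)-q_{\tilde N}(b)|\le CN^{-c}\|b\|^2$ for $\tilde N\ge N$.
\end{lem}

\begin{proof}
Rescale the fine lattice to $N^{-1}\Z^3$, so that $Q_N$ is an average and $\|dB\|^2$ is a Riemann sum. The problem decouples over $k\in[-\pi,\pi]^3$, with unknowns $\hat B_n=\hat B(k+2\pi n)$ for $|n|<N/2$. The operator $d$ becomes exterior multiplication by the vector $\partial_n$ with components $N(e^{i(k+2\pi n)_\nu/N}-1)$. The constraint reads $\sum_n\omega_n\hat B_n=\hat b$, where $\omega_n$ is diagonal and its entries are products of Dirichlet kernels.

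On a complex neighbourhood of $[-\pi,\pi]^3$ independent of $N$, these symbols are analytic, $\omega_0^{-1}$ is bounded, and $|\omega_n|\le C\prod_\nu(1+|n_\nu|)^{-1}$. For $n\ne0$, the continuation of $|\partial_n|^2$ has real part comparable to $|n|^2$.

The modes $n\neq0$ of a gauge transformation can be chosen freely without affecting the constraint, by adjusting its mode $n=0$. We may therefore add to the energy the squared divergence of the modes $n\ne0$ of the one-form, without changing the minimising field strength. Eliminate $\hat B_0$ by the constraint and put $\xi_n=|\partial_n|\hat B_n$ for $n\neq0$. The energy becomes $|\xi|^2+|\beta\hat b-T\xi|^2$, where
\[
\beta=\partial_0\wedge\omega_0^{-1}\;,\qquad T\xi=\beta\sum_{n\ne0}\omega_n\xi_n/|\partial_n|\;.
\]
Its minimiser is $\xi=T^*(1+TT^*)^{-1}\beta\hat b$. This is bounded and analytic on a smaller neighbourhood, still independent of $N$. The same is then true of the field strength as an element of $L^2$ of the unit cell, and the latter is periodic in $k$ by uniqueness.

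Shifting the contour gives \eqref{e:decay} with $|b|$ in place of $|db|$. Now $\cM_N$ annihilates exact one-forms, and it annihilates constant functions because $\beta=0$ at $k=0$. We can thus assume that $a=0$ on the paths $\Gamma_{Xx}$ and that $\psi(X)=0$. Stokes' formula then gives \eqref{e:decay}.

For real $k$, the symbols $\omega_n,\partial_n$ are within $C(1+|n|)^2/N$ of their limits as $N\to\infty$, and the modes $|n|>n_0$ contribute $O(1/n_0)$ to the squared norm. Take $n_0$ to be a small power of $N$. Up to an error $O(N^{-c})\|b\|^2$, the form $q_N(b)$ is then a Riemann sum for the energy of the limiting field strength, truncated to $|n|\le n_0$. This gives the last claim.
\end{proof}

Given $b'$, let $B^*=B^*(b')$ be a linear field with $dB^*=Q_N\cM_{NL}b'$. A minimiser for the constraint $Q_{NL}B=b'$ also minimises among the fields with the same $Q_NB$. Together with the Euler--Lagrange equation, this gives
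\begin{equation}\label{e:twoscale}
\cM_NB^*=\cM_{NL}b'\;,\qquad \langle\cM_{NL}b',\cM_NB\rangle=0\quad\text{if $B$ is finitely supported and }Q_LB=0\;.
\end{equation}
By \eqref{e:jensen} and \eqref{e:decay} we also have, uniformly in $N$ and $L$,
\begin{equation}\label{e:Bstar}
\|dB^*\|_X\le C\sum_Pe^{-c|P-X|}|db'_P|\;.
\end{equation}

We will localise expectations with the following standard coupling.

\begin{lem}\label{le:coupling}
Let $\Psi,\tilde\Psi$ be uniformly convex functions on $\R^n$ with bounded Hessians. Let $\omega$ be a positive diagonal matrix such that $\langle\omega^2\xi,D^2\Psi\,\xi\rangle\ge\kappa|\omega\xi|^2$ everywhere. Then the probability measures proportional to $e^{-\Psi}$ and $e^{-\tilde\Psi}$ have a coupling with
\[
\EE|\omega(\zeta-\tilde\zeta)|^2\le\kappa^{-2}\,\EE|\omega(\nabla\Psi-\nabla\tilde\Psi)(\tilde\zeta)|^2\;.
\]
\end{lem}

\begin{proof}
Take the stationary solutions of the two Langevin equations, driven by the same noise. The time derivative of $|\omega(\zeta-\tilde\zeta)|^2$ is at most $-\kappa|\omega(\zeta-\tilde\zeta)|^2+\kappa^{-1}|\omega(\nabla\Psi-\nabla\tilde\Psi)(\tilde\zeta)|^2$. Now take expectations.
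\end{proof}

\subsection{Ansatz}

Let $\mathcal X$ be the space of pairs $v=(b,y)$, where $y\in\V$ and $b=(a,\psi)$ is a linear field on the cube $\{|x|\le R\}$ with $a=0$ on the paths $\Gamma_{0x}$ and $\psi(0)=0$. We give it the Hilbert norm
\[
|v|^2=|y|^2+|b|^2\;,\qquad |b|^2=\sum_Pw(P)|db_P|^2\;,\qquad w(P)=(1+|P|)^{-4}\;,
\]
where $|P|$ is the distance from the centre of $P$ to the origin. By Stokes' formula, $|b|$ is equivalent to the supremum norm up to a factor $R^C$. For a linear field $B$, let $\Pi_xB$ be the field of this kind whose field strength is $dB$, translated from $x$ to the origin.

Given a good configuration and a site $x$, apply the gauge transformation that is trivial at $x$ and makes $U=1$ on the paths $\Gamma_{xx'}$ with $|x'-x|\le R$. We call this the \emph{frame at $x$}. Writing $U=e^{ga}$ and $\phi=\phi_x+\psi$ in this frame defines $v_x=(b_x,y_x)\in\mathcal X$. Gauge invariant functions on the cube are the same as $G$-invariant functions of $v_x$.

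Suppose that in some gauge $U=e^{gA}$ and $\phi=\phi_\circ+\Psi$ near $x$, where $\phi_\circ$ is constant, and that $B=(A,\Psi)$ and $y_\circ=\alpha^{1/2}\delta\phi_\circ$ are bounded by a power of $p$. Taylor's formula and \eqref{e:relations} give
\begin{equation}\label{e:frames}
v_x=(\Pi_xB,y_\circ)+\cO(\delta)\;,\qquad \big(g^{-1}\log U_P,\ U_{xx'}\phi_{x'}-\phi_x\big)=dB+\cO(\delta)\;.
\end{equation}
In particular, $|v_x|\le C_0p$ for good configurations, with a fixed constant $C_0$.

A \emph{remainder} is a $C^4$ function $r$ on $\mathcal X$ that is invariant under $G$, under the coordinate reflections and under $(\psi,y)\mapsto-(\psi,y)$. Its norm is
\[
\|r\|=\sup_v\|D^4r(v)\|+\sum_{k\le3}\|D^kr(0)\|\;.
\]
We use the same norm for functions $f$ defined on the ball $\{|v|\le2C_0p\}$. Since $\|D^kf(v)\|\le C\|f\|(1+|v|)^{4-k}$, we have
\begin{equation}\label{e:cutoff}
\|\chi(|v|/C_0p)f\|\le C\|f\|\;.
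\end{equation}
Let $\hat q_N(b)$ be $q_N$ evaluated on $b$, set to zero outside the cube of radius $R/4$. Our ansatz for the effective action on good configurations is
\begin{equation}\label{e:ansatz}
H_{N,\mu,r}(u)=\sum_x\Big(\hat q_N(b_x)+|y_x|^4+\mu|y_x|^2+r(v_x)\Big)\;.
\end{equation}

Two features of this ansatz matter. First, $r$ sees the connection only through its field strength, so no mass term for the gauge field can appear. Second, the value of the Higgs field is normalised by its quartic term, while its increments are normalised by its kinetic term. This makes $|y|^4$ marginal, and $|y|^2$ is the only relevant term that survives the symmetries.

As a result, one step multiplies $\|r\|$ by at most a constant. We take $L$ to be a small power of $1/\ell$, so that this constant is beaten by the growth of $\delta$. All other terms can then be estimated crudely.

\begin{prop}\label{pr:step}
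Let $N\ge1$ and $\ell^{-\sigma/2}\le L\le\ell^{-3\sigma}$ be triadic. To every $|\mu|\le R$ and every remainder with $\|r\|\le\delta^{1/2}$ one can associate numbers $\mu',E$ and a remainder $r'$ at scale $\ell'$, with the following properties.

On every torus that is moderate at scale $\ell'$, the image of $\one_{\rm good}\,e^{-H_{N,\mu,r}}du$ under the iterated block average $u\mapsto u'$ has, on the good configurations $u'$, the density
\begin{equation}\label{e:step}
\exp\big(-H_{NL,\mu',r'}(u')-E|\Lambda|+O(\ell)\big)\;.
\end{equation}
If $(\mu,r)=0$, then $|\mu'|+\|r'\|\le\delta^{3/4}$. The differences between two inputs and between the corresponding outputs satisfy
\begin{equation}\label{e:lipschitz}
|\Delta\mu'-L^{3/2}\Delta\mu|\le CL^{3/2}\|\Delta r\|+\delta^{3/4}|\Delta\mu|\;,\qquad
\|\Delta r'\|\le C\|\Delta r\|+\delta^{3/4}|\Delta\mu|\;.
\end{equation}
\end{prop}

In particular, since $(\delta')^{1/2}=L^{1/8}\delta^{1/2}$,
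\begin{equation}\label{e:sizes}
\|r'\|\le C\delta^{1/2}\le\tfrac12(\delta')^{1/2}\;,\qquad |\mu'-L^{3/2}\mu|\le CL^{3/2}\delta^{1/2}\;.
\end{equation}

\section{The renormalisation step}\label{sec:step}

This section proves Proposition~\ref{pr:step}. Capital letters $X,Y$ denote sites of the coarse lattice, and $\square_X$ is the corresponding block of $L^3$ fine sites.

\subsection{Coordinates on the fibres}

\begin{lem}\label{le:fibre}
Let $1\le L\le\ell^{-3\sigma}$ be triadic. There is a direct sum $\mathcal Z$ of at most $CL^3$ copies of $\fg$ and $\V$, and a translation covariant map $u=\mathcal U(u',z)$, defined for $z=(z_X)$ with $z_X\in\mathcal Z$ and $|z_X|\le p^3$, with the following properties.
\begin{enumerate}
\item The block average of $u$ is $u'$. On $\square_X$ and the edges leaving it, $u$ depends only on variables within distance $1$ of $X$. Gauge transforming $u'$ and rotating the $z_X$ accordingly changes $u$ by a gauge transformation that is constant on blocks.
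\item Up to a gauge transformation that is trivial at the centres of the blocks, every good $u$ equals $\mathcal U(u',z)$ for a unique $z$, and $|z_X|\le L^Cp$. In these coordinates $du$ becomes $\exp(-E|\Lambda|+\sum_Xj_X)\,du'dz$, where $E$ is a constant and $j_X=\cO(\delta)$ is local and gauge invariant.
\item There are local linear maps $\cI(b',z)$ and $z(B)$ of norm at most $L^C$, where $z(B)$ depends only on $dB$, such that $Q_L\cI(b',z)=b'$, $z(\cI(b',z))=z$, and $d\cI(b',z(B))=dB$ whenever $db'=dQ_LB$. In the frame at $X$, for $x\in\square_X$,
\[
v_x(u)=\big(\Pi_x\cI(b',z),\,L^{-3/4}y'\big)+\cO(\delta)\;.
\]
\item If $|u|_x\le t\le p$ on the blocks within distance $1$ of $X$, then $|u'|_X\le L^Ct$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider first $L=3$. Fix the gauge so that $U=1$ on the paths $\Gamma_{Xx}$ inside each block. This preserves Haar measure. For a positively oriented coarse edge $XX'$, let $\hat U$ be the variable on the middle edge of $[X,X']$. Write the other edges from $\square_X$ to $\square_{X'}$ as $e^{gz}\hat U$, and the remaining edges inside $\square_X$ as $e^{gz}$. Write $\phi_x$ as the block mean of $\phi$ plus $z$, for $x$ other than the centre. All these variables $z$ are attached to $X$. They are holonomies of short contractible loops or sums of covariant differences, so they are bounded by $C\max|u|_x$.

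Formula \eqref{e:block} now reads $\bar U=\exp(g\Theta(z,\hat U))\hat U$, where $\Theta$ is smooth and is $O(|z|)$ together with its derivatives in $\hat U$. The map $\hat U\mapsto\bar U$ is thus a diffeomorphism of $G$ close to the identity, with Jacobian $1+O(g|z|)$. Inverting it defines $\mathcal U$. The terms $j_X$ come from this Jacobian and from the density of Haar measure in exponential coordinates.

Let $\cI$ and $z(B)$ be the linearisations of these changes of variables. The linearisation of \eqref{e:block} is $Q_3$ in the gauge we have chosen, and differs from $Q_3$ by an exact one-form in any other gauge. This gives the identities in (3), and the expansion of $v_x$ follows from \eqref{e:frames}. Property (4) follows from Stokes' formula and \eqref{e:relations}.

For general $L$, iterate this construction $\log_3L$ times, attaching each variable to the coarse block that contains it. Each iteration multiplies all bounds by a constant, which accounts for the factors $L^C$.
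\end{proof}

\subsection{Expansion of the action}

The estimates below hold whenever $u'$ is good. Those that are local around $X$ also hold whenever $|v'_X|\le2C_0p'$.

We centre the fibre variables at the Gaussian minimiser. Taking $X$ as the origin, let $\hat b'_X$ be $b'_X$ set to zero outside the cube of radius $R'/8$, and write
\[
z_X=z_0\big(B^*(\hat b'_X)\big)+\zeta_X\;.
\]
This is a gauge covariant translation of $z$. By \eqref{e:decay} and \eqref{e:Bstar}, truncations at distance $L$ or more cause only tiny errors. By \eqref{e:frames}, changes of frame are linear up to $\cO(\delta)$. Hence, in the frame at $X$ and for $x\in\square_X$,
\begin{equation}\label{e:vx}
v_x=\big(\Pi_xB^*(b')+\Pi_x\cI(0,\zeta),\ L^{-3/4}y'\big)+\cO(\delta)\;.
\end{equation}
Since $p=L^\eta p'$, this and \eqref{e:Bstar} show that for good $u'$,
\begin{equation}\label{e:sandwich}
\{\max_X|\zeta_X|\le p^{1/2}\}\subset\{\zeta:u\text{ is good}\}\subset\{\max_X|\zeta_X|\le p^2\}\;.
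\end{equation}

Let $\zeta^X$ be the family $(\zeta_Y)_{|Y-X|\le5}$ in the frame at $X$, translated to the origin. By \eqref{e:vx} and \eqref{e:twoscale},
\[
\sum_{x\in\square_X}\hat q_N(b_x)=\hat q_{NL}(b'_X)+\big\langle\cM_{NL}\hat b'_X,\cM_N\cI(0,\zeta^X)\big\rangle_0+\frac12\|\cM_N\cI(0,\zeta^X)\|_0^2+\cO(\delta)\;.
\]
Sum the middle term over $X$ and collect the terms containing a given $\zeta_Y$. In the frame at $Y$, they add up to $\langle\cM_{NL}b',\cM_N\cI(0,\zeta_Y)\rangle+\cO(\delta)$. This is $\cO(\delta)$ by the orthogonality in \eqref{e:twoscale}.

The potential is easier. By \eqref{e:vx}, the sums of $|y_x|^4$ and of $|y_x|^2$ over $\square_X$ equal $|y'_X|^4$ and $L^{3/2}|y'_X|^2$, up to $\cO(\delta)$. We arrive at the exact identity
\begin{equation}\label{e:expansion}
H_{N,\mu,r}(u)-\sum_Xj_X=H_{NL,L^{3/2}\mu,0}(u')+\frac12\cT(\zeta)+\sum_XW_X\;,
\end{equation}
where
\[
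\cT(\zeta)=\sum_X\|\cM_N\cI(0,\zeta^X)\|_0^2\;,\qquad W_X=W_X^0+\mu W_X^1+\sum_{x\in\square_X}r(v_x)\;.
\]
Here $W^0_X,W^1_X=\cO(\delta)$ do not depend on $(\mu,r)$. Each $W_X$ is gauge invariant. It depends on $u'$ within distance $R'/4$ of $X$, and on $\zeta$ within distance $R_1/2$, where $R_1=2R/L+20$. Note that $R'/R_1\ge L^{1/2}$.

The form $\cT$ depends on $u'$ and has range $10$. We claim that
\begin{equation}\label{e:coercive}
L^{-C}|\zeta|^2\le\cT(\zeta)\le L^C|\zeta|^2\;.
\end{equation}
The upper bound is clear. For the lower bound, work in the frame at $X$ and discard the $\zeta_Y$ with $|Y-X|>6$. Lemma~\ref{le:fibre}(3) and \eqref{e:jensen} give
\[
|\zeta_X|^2\le L^C\sum_{|Y-X|\le1}\|\cM_N\cI(0,\zeta)\|_Y^2\;.
\]
Each term on the right differs from the corresponding term of $\cT$ by at most $\delta p^C\sum_{|Y-X|\le6}|\zeta_Y|^2$. Summing over $X$ proves \eqref{e:coercive}.

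\subsection{Integration of the fluctuations}

From now on we replace each $\zeta_Y$ by $\chi(|\zeta_Y|/p^2)\zeta_Y$ inside the $W_X$. By \eqref{e:sandwich} this changes nothing on good configurations. The $W_X$ are now defined for all $\zeta$, and their derivatives up to order four are bounded by $\delta^{1/2}p^C$. For $t\in[0,1]$ set
\[
\Psi_t=\frac12\cT+t\sum_XW_X\;,
\]
and write $\langle\cdot\rangle_t$ for the expectation under the probability measure proportional to $e^{-\Psi_t}d\zeta$.

Fix $X$ and let $\omega_Y=e^{-|Y-X|/R_1}$. Conjugation by $\omega$ changes $\cT$ by at most $L^C/R_1$ in norm, and it changes the bound on the Hessian of $\sum W_Y$ by a constant factor. By \eqref{e:coercive} and our choice of exponents, $\Psi_t$ therefore satisfies the hypothesis of Lemma~\ref{le:coupling} with $\kappa=L^{-C}$.

\paragraph{Removing the constraint.}
Comparing $\Psi_t$ with $\Psi_0$ by Lemma~\ref{le:coupling} gives $|\langle\zeta_X\rangle_t|\le1$. Since $D^2\Psi_t\ge L^{-C}$, Gaussian concentration for uniformly log-concave measures shows that $|\zeta_X|>p^{1/2}$ has probability at most $\exp(-pL^{-C})$. A moderate torus has at most $\ell^{-4}$ sites. By \eqref{e:sandwich} we may thus integrate over all $\zeta$, at the cost of a tiny relative error. Up to a constant multiple of $|\Lambda|$, we have
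\begin{equation}\label{e:freeenergy}
-\log\int e^{-\Psi_1}d\zeta=\frac12\tr\log\cT+\sum_X\int_0^1\langle W_X\rangle_t\,dt\;.
\end{equation}

\paragraph{The determinant.}
Let $\Theta$ be the upper bound in \eqref{e: coercive}, and expand
\[
\log\cT=\log\Theta-\sum_{n\ge1}\frac1n(1-\cT/\Theta)^n\;.
\]
The terms with $n>R'/100$ are tiny. Half the trace of the diagonal block at $X$ of the truncated series is a gauge invariant function of $u'$ within distance $R'/4$ of $X$. We call it $J(v'_X)$. In the frame at $X$, the operator $\cT$ differs on this region by $\cO(\delta)$ from its value $\cT_0$ at $u'=(1,0)$. Hence $J-J(0)=\cO(\delta)$.

\paragraph{The interaction.}
Let $\langle\cdot\rangle_t^X$ be the measure obtained by setting $\zeta=0$ outside the box of radius $R'/4$ around $X$. Apply Lemma~\ref{le:coupling} with
\[
\tilde\Psi(\zeta)=\Psi_t(\zeta\one_{\rm box})+\tfrac12|\zeta\one_{{\rm box}^c}|^2\;.
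\]
The two gradients agree except where $\omega\le\exp(-cL^{1/2})$, and the second moments of $\tilde\zeta$ are bounded by a power of $1/\ell$. So $\langle W_X\rangle_t-\langle W_X\rangle_t^X$ is tiny. The second of these expectations is gauge invariant and depends only on $u'$ within distance $R'$ of $X$.

We conclude that, up to a constant multiple of $|\Lambda|$ and a tiny error, \eqref{e:freeenergy} equals $\sum_Xf(v'_X)$, where
\[
f=J-J(0)+\int_0^1\langle W_0\rangle_t^0\,dt\;.
\]
This function is defined on the ball $\{|v'|\le2C_0p'\}$, is $G$-invariant, and does not depend on the torus. The density that we are computing is invariant under the reflections and under $\varphi\mapsto-\varphi$. We may therefore average $f$ over these symmetries. This is a linear operation which does not increase any of the bounds below.

\subsection{Power counting}

Let $\gamma$ be the centred Gaussian measure on the box with quadratic form $\cT_0$. The box carries at most $p^C$ variables. On it, $\Psi_t-\frac12\cT_0$ and its first four derivatives in $v'$ are bounded by $\delta^{1/2}p^C(1+|\zeta|^2)$. By \eqref{e:coercive}, the density of $\langle\cdot\rangle_t^0$ with respect to $\gamma$ is therefore $1+O(\delta^{1/2}p^C)$, as a $C^4$ function of $v'$ with values in $L^2(\gamma)$. In the same norm, it varies by at most $p^C(\delta|\Delta\mu|+\|\Delta r\|)$ when $(\mu,r)$ varies. It follows that
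\begin{equation}\label{e:split}
f=f_0+f_1\;,\qquad f_0(v')=\sum_{x\in\square_0}\EE_\gamma\, r(v_x)\;,
\end{equation}
where $\|f_1\|\le\delta p^C$ at $(\mu,r)=0$, and $\|\Delta f_1\|\le\delta p^C|\Delta\mu|+\delta^{1/2}p^C\|\Delta r\|$.

It remains to study $f_0$, which is linear in $r$. Here we need two bounds that are uniform in $L$. The first is
\begin{equation}\label{e:isometry}
\sum_{x\in\square_0}|\Pi_xB^*(b')|^2\le C|b'|^2\;.
\end{equation}
Indeed, if $P$ meets $\square_Y$ then $\sum_{x\in\square_0}w(P-x)\le Cw(Y)$. Only blocks with $|Y|\le R_1$ contribute, so the way in which $b'$ is extended outside its cube is immaterial. By \eqref{e:Bstar}, the left hand side is at most $C\sum_Yw(Y)\sum_Pe^{-c|P-Y|}|db'_P|^2\le C|b'|^2$.

The second bound is
\begin{equation}\label{e:moments}
\EE_\gamma|v_x|^4\le C\qquad\text{at }v'=0\;.
\end{equation}
To see this, note that $\|d\cI(0,\zeta)\|^2\le2\cT_0(\zeta)$ by \eqref{e:jensen}, the truncation errors being tiny. Each component of $d\cI(0,\zeta)$ thus has variance at most $2$ under $\gamma$. The cutoff on $\zeta$ is active only with tiny probability, and $w$ is summable, so \eqref{e:moments} follows from \eqref{e:vx}.

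Now differentiate $f_0$ exactly $i$ times in $b'$ and $j$ times in $y'$, in unit directions, and use \eqref{e:vx}. Each $y'$-derivative produces a factor $L^{-3/4}$. Each $b'$-derivative produces a factor $|\Pi_xB^*|$. By \eqref{e:isometry}, the sum over $x$ of a product of $i$ such factors is at most $CL^{\frac32(2-i)_+}$. All other terms in the chain rule are bounded by $\delta p^C\|r\|$. Therefore
\begin{equation}\label{e:power}
\|\partial_{b'}^i\partial_{y'}^jf_0\|\le CL^{\frac32(2-i)_+-\frac34j}\|r\|\;.
\end{equation}
This holds on the whole ball if $i+j=4$. By \eqref{e:moments}, it holds at $v'=0$ if $i+j\le3$.

The exponent in \eqref{e:power} is positive only for $i=0$, $j\le3$, and for $i=1$, $j\le1$. Since $f$ is even in $(\psi',y')$, the corresponding Taylor terms of $f$ are
\[
f(0)+\mathfrak l(a')+\mathfrak m|y'|^2+\sum_x\langle y',k(x)\psi'(x)\rangle\;.
\]
Here we used that $\V$ is irreducible. Let $f_2$ be $f$ minus these four terms, which we now treat in turn.

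The constant $f(0)$ goes into $E$. The coefficient $\mathfrak m$ defines the new mass $\mu'=L^{3/2}\mu+\mathfrak m$.

Write $\mathfrak l(a')=\sum_P\langle l_P,da'_P\rangle$. By $G$-invariance we can take the $l_P$ central. By reflection invariance we can arrange that they sum to zero over the plaquettes of each orientation. The central part of $da'_P$ is exactly that of $\log U'_P/g'$, in every frame. Hence $\sum_X\mathfrak l(a'_X)=0$, and this term can be dropped.

In the last term, $k(x)$ commutes with $G$ and $k(-x)=k(x)$. When summing over $X$, pair $(X,x)$ with $(X+x,-x)$. Let $\Omega_x$ be the holonomy of the loop $\Gamma_{0x}\Gamma_{x0}$ in the frame at $X$. Using \eqref{e:relations}, we find that the sum is unchanged if we replace the term by
\[
f_3=\frac12\alpha^{1/2}\delta'\sum_x\Big(\big\langle\phi'(x),k(x)(\Omega_x-1)\phi'(0)\big\rangle-\big\langle\psi'(x),k(x)\psi'(x)\big\rangle\Big)\;.
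\]
Since $\alpha^{1/2}\delta'\phi'(x)=y'+\cO(\delta)$ and $(\Omega_x-1)\phi'(0)=\cO(\delta)$, we have $\|f_3\|\le\delta p^C\|f\|$, and $f_3$ depends linearly on $f$.

Finally, set $r'=\chi(|v'|/C_0p')(f_2+f_3)$. The cutoff equals $1$ on good configurations, so \eqref{e:step} holds. The remaining claims of Proposition~\ref{pr:step} follow from \eqref{e:split}, \eqref{e:power} and \eqref{e:cutoff}. \qed

\section{Uniform bounds and convergence}\label{sec:uniform}

\subsection{Mass renormalisation}

Let $\ell_j=3^{-n_j}$, with $n_0=1$ and $n_{j+1}=\lceil(1+\sigma)n_j\rceil$, and let $j_0$ be the first index for which $\ell_j$ is small. Given a sufficiently small $\eps$, let $k$ be maximal with $\ell_{k+1}\ge\eps$. We call $\eps<\ell_k<\dots<\ell_{j_0}$ the \emph{levels}. The ratios of consecutive levels are in the range allowed by Proposition~\ref{pr:step}. A subscript $j$ refers to the level $\ell_j$.

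By \eqref{e:frames} and \eqref{e:cutoff}, the action \eqref{e:action} equals $H_{1,\mu,r}$ on good configurations. Here $\mu=\eps^{3/2}M$, while $r$ is independent of $M$ and $\|r\|\le\delta^{1/2}$. Starting from there, we apply Proposition~\ref{pr:step} for as long as $|\mu|\le R$.

We make one adjustment so that the steps eventually become independent of $\eps$. Fix an integer $n_\star\ge1/c$, with $c\le1$ as in the last claim of Lemma~\ref{le:linear}. At level $\ell$ we use
\[
N=N(\ell)=\min\{\ell/\eps,\ \ell^{-n_\star}\}\;.
\]
After each step we add $\hat q_{NL}-\hat q_{N(\ell')}$, multiplied by the cutoff, to $r'$. By Lemma~\ref{le:linear} this term has norm at most $\ell'p^C$. It does not depend on $(\mu,r)$. So \eqref{e:lipschitz} and the second bound in \eqref{e:sizes} are unaffected, and $\|r\|\le\delta^{1/2}$ at every level. The steps that start at a level $\ell$ with $\eps\le\ell^{1+n_\star}$ no longer depend on $\eps$.

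We say that $M$ is \emph{admissible down to} a level $\ell$ if $|\mu|\le R$ at all levels from $\eps$ to $\ell$. Let $\mathfrak G_\ell$ be the event that the fields at all these levels are good. If $M$ is admissible and $\Lambda$ is moderate, then the image of $\one_{\mathfrak G_\ell}e^{-S}du$ under $u\mapsto u^\ell$ is
\begin{equation}\label{e:effective}
\one_{\rm good}\,\exp\big(-H_\ell-E_\ell|\Lambda|+O(\ell)\big)\,du\;.
\end{equation}
Here $H_\ell$ is of the form \eqref{e:ansatz}, and neither its parameters nor $E_\ell$ depend on $\Lambda$.

\begin{lem}\label{le:flow}
\begin{enumerate}
\item For fixed $\eps$, the masses that are admissible down to $\ell_j$ form an interval, which $\mu_j$ maps homeomorphically onto $[-R_j,R_j]$. Any two of them satisfy
\[
\Delta\mu_j=\big(1+O(\delta_j^{1/2})\big)\ell_j^{3/2}\Delta M\;,\qquad \|\Delta r_j\|\le\delta_j^{1/2}|\Delta\mu_j|\;.
\]
\item Consider two lattice spacings, both at most $\ell_k^{1+n_\star}$ for some $k\ge j$. Take for each a mass that is admissible down to $\ell_j$, in such a way that the values of $\mu_j$ agree. Then $|\Delta\mu_i|+\|\Delta r_i\|\le\ell_k^{1/10}$ for all $j\le i\le k$.
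\end{enumerate}
\end{lem}

\begin{proof}
At level $\eps$ we have $\Delta r=0$. If $\|\Delta r\|\le\delta^{1/2}|\Delta\mu|$, then \eqref{e:lipschitz} gives $\Delta\mu'=(1+O(\delta^{1/2}))L^{3/2}\Delta\mu$ and $\|\Delta r'\|\le C\delta^{1/2}|\Delta\mu|$. So this condition propagates, and the relative errors are summable. By \eqref{e:sizes}, the image of $[-R,R]$ contains $[-R',R']$. This proves (1).

For (2), both trajectories evolve under the same maps from level $\ell_k$ on. Let $C$ be the constant in \eqref{e:lipschitz}. The condition $|\Delta\mu|>2C\|\Delta r\|$ is preserved by these maps. Since $\Delta\mu_j=0$, it can never hold. Hence $|\Delta\mu_i|\le2C\|\Delta r_i\|$ and $\|\Delta r_{i-1}\|\le2C\|\Delta r_i\|$. Starting from $\|\Delta r_k\|\le2\ell_k^{1/8}$, we lose at most a constant to the power $k+1$. Since $k\lesssim_\sigma\log\log(1/\ell_k)$, the claim follows.
\end{proof}

We define $M_\eps$ to be the mass that is admissible down to $\ell_{j_0}$ and has $\mu_{j_0}=0$. Reading \eqref{e:sizes} backwards shows that its trajectory has $|\mu_j|\le1$ at all levels. By Lemma~\ref{le:flow}(1), the mass $M_\eps+m$ is then admissible down to $\ell_j$ whenever $|m|\le\frac34R_j\ell_j^{-3/2}$.

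\begin{lem}\label{le:converge}
For $m$ in this range, the parameters $(\mu_j,r_j)$ belonging to $M_\eps+m$ converge as $\eps\to0$, uniformly in $m$.
\end{lem}

\begin{proof}
Compare two lattice spacings at the same $m$, and put $D_i=\ell_i^{-3/2}(|\Delta\mu_i|+\|\Delta r_i\|)$. For $m=0$, Lemma~\ref{le:flow}(2) shows that $D_i\to0$ for each $i$ as both spacings vanish. For general $m$, Lemma~\ref{le:flow}(1) then gives $\limsup D_i\le C|m|\delta_i^{1/2}$ for every $i\ge j$. By \eqref{e:lipschitz}, $D_{i-1}\le CD_i$ once both spacings are small enough. Hence $\limsup D_j\le C^{i+1-j}|m|\delta_i^{1/2}$, which vanishes as $i\to\infty$.
\end{proof}

\subsection{Large fields}

The measure $\PP_{\eps,\Lambda,M}$ is reflection positive with respect to coordinate planes through sites. Indeed, it is invariant under the reflection, and the two halves of the torus are independent given the variables in the two planes that separate them.

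We use the chessboard estimate \cite{FILS78}, \cite[Theorem~5.8]{Bis09} in the following form. Tile the torus by closed cubes of side $n$, with an even number of them in each direction. Let $\mathfrak B$ be an event that depends on one cube, and transport it to the others by reflections. Then the probability that $\mathfrak B$ occurs in $k$ given cubes is at most $\PP(\mathfrak B\text{ occurs in all cubes})^{kn^3/|\Lambda|}$.

\begin{lem}\label{le:chess}
Suppose that $|\log Z_\Lambda+E|\Lambda||\le D$ for the eight tori with sides in $\{2n,4n\}$, and let $\pi$ be the probability of $\mathfrak B$ on the cubic torus of side $2n$. Then, on every torus with sides in $2n\N$, the probability that $\mathfrak B$ occurs in $k$ given cubes is at most $(e^{2D}\pi^{1/8})^k$.
\end{lem}

\begin{proof}
Let the sides be $2nk_\nu$, and let $Z_\Lambda(\mathfrak B)$ be the partition function restricted to the event that $\mathfrak B$ occurs in all cubes. As a function of any one $k_\nu$ it has the form $\tr(TT^*)^{k_\nu}$, where $T$ is the transfer operator of a slab of thickness $n$. The same holds for $Z_\Lambda$. Using $\tr(TT^*)^k\le(\tr TT^*)^k$ in each direction, we get
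\[
Z_\Lambda(\mathfrak B)^{n^3/|\Lambda|}\le Z_{(2n)^3}(\mathfrak B)^{1/8}\le\pi^{1/8}\exp(D/8-En^3)\;.
\]

The same representation shows that $F=\log Z_\Lambda+E|\Lambda|$ is convex in each $k_\nu$ and that $F(k_\nu)\le k_\nu F(1)$. So if $|F|\le D$ at $k_\nu=1,2$, then $|F|\le2k_\nu D$ for all $k_\nu$. Applying this in the three directions in turn gives $|F|\le D|\Lambda|/n^3$. Therefore $Z_\Lambda^{n^3/|\Lambda|}\ge\exp(-D-En^3)$, and the chessboard estimate concludes the proof.
\end{proof}

Let $n(\ell)$ be the smallest triadic number that is at least $10R\ell$. The following is our a priori bound.

\begin{prop}\label{pr:large}
Let $M$ be admissible down to the level $\ell$. On every torus with sides in $2n(\ell)\N$, and for every site $x$,
\[
\PP_{\eps,\Lambda,M}\big(|u^\ell|_x>p^{1/2}\big)\le\exp(-p^{3/4})\;.
\]
\end{prop}

\begin{proof}
We argue by induction over the levels, starting from $\eps$. Let $n=n(\ell)$, and consider first one of the eight tori with sides in $\{2n,4n\}$. It is moderate and has $\cN\le CR^3$ sites at level $\ell$.

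Suppose that $\ell>\eps$. By Lemma~\ref{le:fibre}(4), the event $\mathfrak G_\ell$ occurs as soon as $|u^{\tilde\ell}|_x\le p(\tilde\ell)^{1/2}$ for all levels $\tilde\ell<\ell$ and all sites. The induction hypothesis gives
\begin{equation}\label{e:union}
\PP(\mathfrak G_\ell^c)\le\sum_{\tilde\ell<\ell}\tilde\ell^{-3}\exp\big(-p(\tilde\ell)^{3/4}\big)\le\exp(-100p^{3/4})\;,
\end{equation}
because $p(\tilde\ell)/p$ is at least a positive power of $1/\tilde\ell$.

On good configurations we have $|r(v_x)|\le C\delta^{1/2}p^4\le1$. Using \eqref{e:jensen}, \eqref{e:frames}, $\hat q_N\ge0$ and $|\mu|\le R$, we obtain for every site $x_0$
\begin{equation}\label{e:stability}
H_\ell(u)\ge c|u|_{x_0}^2+\frac14\sum_x|y_x|^4-C\cN R^2\;.
\end{equation}
In the other direction, $H_\ell\le C\cN R$ on the set where $|U_{xx'}|\le gp^{-C}$ and $|\phi_x|\le p^{-C}$ everywhere. This set has measure at least $e^{-C\cN R}$. By \eqref{e:effective} and \eqref{e:union}, it follows that
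\[
\big|\log Z_\Lambda+E_\ell|\Lambda|\big|\le CR^5\;,\qquad
\PP\big(|u^\ell|_x>p^{1/2}\big)\le e^{CR^5-cp}+e^{-100p^{3/4}}\;.
\]
If $\ell=\eps$, the same conclusions hold with $E_\ell=0$, because $S$ itself satisfies \eqref{e:stability} on all configurations.

The event in the statement depends only on lattice variables within distance $2\ell$ of $x$. We may thus apply Lemma~\ref{le:chess} to a cube of side $n$ that contains them. Since $R^5=p^{1/4}$, the claim follows.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\Lambda$ and a bounded set of values of $m$. For $j$ large, $M_\eps+m$ is admissible down to $\ell_j$, the torus is moderate, and its sides lie in $2n(\ell_j)\N$. Proposition~\ref{pr:large} and a union bound give $\PP(\mathfrak G_{\ell_j}^c)=O(\ell_j)$, uniformly in $\eps$.

By \eqref{e:effective}, the law of $u^{\ell_j}$ is therefore within $O(\ell_j)$ in total variation of the probability measure proportional to $\one_{\rm good}\,e^{-H_{\ell_j}}du$. By Lemma~\ref{le:converge}, $H_{\ell_j}$ converges uniformly on the good set as $\eps\to0$.

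For $\ell\ge\ell_j$, the field $u^\ell$ is a fixed function of $u^{\ell_j}$. So the total variation distance between the laws of $u^\ell$ for two vanishing lattice spacings has upper limit $O(\ell_j)$. Letting $j\to\infty$ shows that these laws are Cauchy. The limits are consistent, and Kolmogorov's theorem gives $\nu_{\Lambda,m}$.

For \eqref{e:tail}, let $\ell_{j+1}\le\ell<\ell_j$. Apply Proposition~\ref{pr:large} at level $\ell_{j+1}$ to the polynomially many sites near $x$. By Lemma~\ref{le:fibre}(4), we have $|u^\ell|_x\le p(\ell)$ outside an event of probability at most $\exp(-\ell^{-\eta/2})$. In the original variables this implies \eqref{e:tail}.
\end{proof}

\section{Phase transition}\label{sec:transition}

The plan is to compare the continuum theory with a lattice theory whose spacing $h$ is only logarithmically small in $\alpha$. On a torus of logarithmic size, that lattice theory can be computed by Laplace's method. Lemma~\ref{le:chess} then carries the result to all volumes.

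In this section $\alpha\to0$, and constants may depend on $\eta$ and $\sigma$. Let $K$ be the smallest triadic number that is at least $\log(1/\alpha)$. Let $\ell=\ell_j$ be the first scale of our sequence with $R\ge K^2$. Let $k$ be the first index with $\ell_k\le\ell^{100}$, and put $h=\ell_k^{1+n_\star}$. Then $\ell$ is small and $1/h\le K^C$. The eight tori with sides in $\{2K,4K\}$ are moderate at scale $\ell$. Until the last step, $\Lambda$ is one of them.

\subsection{The one-loop potential}

Set $I(\tau)=(2\pi)^{-3}\int_{[-\pi,\pi]^3}\log\big(\tau+\sum_\nu(2-2\cos k_\nu)\big)\,dk$, and
\[
\cV(\varphi)=|\varphi|^4+M|\varphi|^2+h^{-3}\tr\big(I(h^2\sR_\varphi^*\sR_\varphi)-I(0)\big)\;.
\]
The lattice Green function at the origin satisfies $I'(\tau)=I'(0)-\sqrt\tau/4\pi+O(\tau)$ for all $\tau\geq0$. By irreducibility, $\tr\sR_\varphi^*\sR_\varphi$ is a multiple of $|\varphi|^2$. Hence, for some constant $c_1$,
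\begin{equation}\label{e:potential}
\cV(\varphi)=|\varphi|^4+t|\varphi|^2-\frac1{6\pi}\tr(\sR_\varphi^*\sR_\varphi)^{3/2}+O(h|\varphi|^4)\;,\qquad t=M+c_1/h\;.
\end{equation}

\begin{lem}\label{le:laplace}
Consider $\PP_{h,\Lambda,M}$ with $|M|\le h^{-2}$. There is $E$ independent of $\Lambda$ such that $\log Z_\Lambda=-E|\Lambda|+O(K)$. With probability at least $1-e^{-K^4}$, all the $|\varphi^\ell_x|$ are within $h$ of each other. For every interval $J$, the probability that $|\varphi_x^\ell|\in J$ for some $x$ is at most
\[
e^{-K^4}+\exp\Big(CK-|\Lambda|\big(\inf\{\cV(\varphi):\operatorname{dist}(|\varphi|,J)\le h\}-\inf\cV\big)\Big)\;.
\]
\end{lem}

\begin{proof}
In this proof $g=(\alpha h)^{1/2}$, so that $g^cK^C\to0$ for all $c,C>0$. The number $\cN$ of sites is at most $K^C$. We have $Z_\Lambda\ge e^{-K^C}$, by restricting to a neighbourhood of the trivial configuration. So, outside an event of probability $e^{-K^4}$, the first two sums in \eqref{e:action} and all the $|\varphi_x|$ are bounded by $K^C$. We work on this set.

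\paragraph{Step 1: reduction to a Gaussian integral.}
Cut the torus open and fix $U=1$ on the paths $\Gamma_{0x}$. Let $\mathsf u_1,\mathsf u_2,\mathsf u_3$ be the variables on the three edges that close up the coordinate axes. Let $U^0$ be the connection that equals $\mathsf u_\nu$ on all edges crossing the cut in direction $\nu$, and equals $1$ elsewhere. Write
\[
U=e^{ga}U^0\;,\qquad h\varphi=h\varphi_0+g\psi\;.
\]
The field $\zeta=(a,\psi)$ lies in the space $\mathcal S$ of linear fields that vanish on the paths $\Gamma_{0x}$, on the three special edges and at the origin. By Stokes' formula, $|\zeta|\le K^C$. It follows that $|\varphi^\ell_x|=|\varphi_0|+O(gK^C)$ for all $x$, which proves the second claim.

Moreover, up to errors $O(gK^C)$, the $\mathsf u_\nu$ commute and fix $\varphi_0$. We use \L ojasiewicz's inequality \cite[Section~6]{BM88}: on a compact set, the distance to the zero set of a real analytic function is bounded by a constant times a positive power of its modulus. After rescaling $\varphi_0$ to the unit ball, it yields $(\mathsf u^\circ,\varphi^\circ)$ within distance $g^c$ of $(\mathsf u,\varphi_0)$ for which these relations hold exactly.

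Let $d$ be the covariant derivative of the corresponding flat connection, and put $\sR=h\sR_{\varphi^\circ}$. Define
\[
\cD_1(a,\psi)=(da,\ d\psi+\sR a)\;,\qquad \cD_0\vartheta=(-d\vartheta,\ \sR\vartheta)\;,
\]
so that $\cD_1\cD_0=0$. For some $f_0$ that depends only on $(\mathsf u,\varphi_0)$,
\[
S=\tfrac12\|f_0+\cD_1\zeta\|^2+|\Lambda|\big(|\varphi_0|^4+M|\varphi_0|^2\big)+o(1)\;.
\]
The integral of $e^{-\frac12\|f_0+\cD_1\zeta\|^2}$ over $\mathcal S$ is largest when $f_0=0$. So we have to compute the determinant of $\cD_1^*\cD_1$ on $\mathcal S$.

\paragraph{Step 2: change of gauge.}
Every linear field can be written uniquely as $B=\zeta+\cD_0\vartheta+\beta$, where $\zeta\in\mathcal S$, $\vartheta(0)=0$, and $\beta$ is supported on the three special edges and the origin. This change of variables is triangular and has Jacobian $1$. Consider the quadratic form
\[
F(B)=\|\cD_1\zeta\|^2+\|\beta\|^2+\sum_{x\ne0}|\cD_0^*B(x)|^2\;.
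\]
Let $\Delta_0=\cD_0^*\cD_0$, and let $\Delta_0^\circ$ be its restriction to $\{\vartheta(0)=0\}$. Integrating $e^{-F/2}$ over $\vartheta$ first gives
\[
\det F=\det(\cD_1^*\cD_1|_{\mathcal S})\,(\det\Delta_0^\circ)^2\;.
\]
By Stokes' formula, these three forms have spectrum in $[K^{-C},K^C]$. On a subspace of bounded codimension, $F$ agrees with $\Delta_1=\cD_1^*\cD_1+\cD_0\cD_0^*$. Let $\varrho$ be a sufficiently large negative power of $K$. Interlacing of eigenvalues gives
\[
\log\det(\cD_1^*\cD_1|_{\mathcal S})=\log\det(\Delta_1+\varrho)-2\log\det(\Delta_0+\varrho)+O(\log K)\;.
\]

\paragraph{Step 3: the determinants.}
Write $\Delta\geq0$ for the covariant lattice Laplacian. Since $\sR$ commutes with $d$, we have $\Delta_0=\Delta+\sR^*\sR$, and $\Delta_1$ is the direct sum of three copies of $\Delta_0$ and one copy of $\Delta+\sR\sR^*$. Diagonalising the commuting operators $\mathsf u^\circ_\nu$ and $\sR^*\sR$ (respectively $\sR\sR^*$) reduces these to scalar operators $\Delta+\tau$ with twisted periodic boundary conditions.

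Let $\mathsf p_t$ be the heat kernel on $\Z^3$. For each of these operators, the method of images gives
\[
\big|\log\det(\Delta+\tau+\varrho)-\cN I(\tau+\varrho)\big|\le\int_0^\infty e^{-t\varrho}\,\cN\sum_{\mathsf w\ne0}\mathsf p_t(\mathsf w)\,\frac{dt}t\;,
\]
where $\mathsf w$ runs over the period lattice. The standard heat kernel bounds give $\cN\sum_{\mathsf w\ne0}\mathsf p_t(\mathsf w)\le C\min\{1,t\}$, so the right hand side is $O(\log K)$. The operators $\sR^*\sR$ and $\sR\sR^*$ have the same nonzero eigenvalues. Therefore
\[
\tfrac12\log\det(\cD_1^*\cD_1|_{\mathcal S})=\text{const}\cdot\cN+\cN\tr\big(I(\sR^*\sR)-I(0)\big)+O(\log K)\;.
\]

\paragraph{Step 4: the remaining variables.}
The dimension of $\mathcal S$ is a constant multiple of $\cN$, up to a bounded term, and $|\log g|\le CK$. The integral over $\zeta$ is thus at most $\exp(-|\Lambda|(E'+\cV(\varphi_0))+CK)$, with $E'$ independent of $\Lambda$. The variables $(\mathsf u,\varphi_0)$ range over a set of volume at most $e^{CK}$.

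For a matching lower bound, restrict the $\mathsf u_\nu$ to distance $g^2$ from the identity and $\varphi_0$ to distance $g$ from a minimiser of $\cV$. This set has volume at least $e^{-CK}$, and on it $f_0=o(1)$. The first and third claims follow, with $E=E'+\inf\cV$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:transition}]
For $\mu\in[-R,R]$, Lemma~\ref{le:flow}(1) provides a mass $M$ for the lattice spacing $h$ such that $\mu_j=\mu$. By admissibility, $|M|\le h^{-2}$. Let $t(\mu)$ be the corresponding parameter in \eqref{e:potential}. It is continuous in $\mu$, and
\begin{equation}\label{e:slope}
t(\mu)-t(\tilde\mu)=(1+o(1))\,\ell^{-3/2}(\mu-\tilde\mu)\;.
\end{equation}

\paragraph{Step 1: comparison.}
Let $\eps\le h$, and take a mass $M_\eps+m$ with $\mu_j=\mu$. Write $\PP^\eps$ and $\PP^h$ for the two measures. By Lemma~\ref{le:flow}(2), their parameters at level $\ell$ differ by at most $\ell^{10}$. Their effective actions therefore differ by $o(1)$ on the good set. By Proposition~\ref{pr:large}, the event $\mathfrak G_\ell$ has probability at least $1-e^{-K^4}$ under both measures. So \eqref{e:effective} gives
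\begin{equation}\label{e:compare}
\PP^\eps(u^\ell\in\cdot\,)\le2\,\PP^h(u^\ell\in\cdot\,)+e^{-K^4}\;.
\end{equation}
It also shows that the two values of $\log Z_\Lambda$ differ by a constant multiple of $|\Lambda|$, up to $o(1)$. By Lemma~\ref{le:laplace}, the measure $\PP^\eps$ thus satisfies the hypothesis of Lemma~\ref{le:chess} with $n=K$ and $D=CK$.

\paragraph{Step 2: the range of $t$.}
We check that $t(\mu)$ passes through all values of order one. Take $\mu=-R/2$, and let $\cN$ now be the number of sites at level $\ell$. On the good set,
\[
H_\ell\ge\sum_x\big(|y_x|^2-R/4\big)^2-\cN R^2/16-\cN\;.
\]
The good set has measure at most $e^{C\cN R}$. Near a constant configuration with $|y|^2=R/4$, we have $H_\ell\le-\cN R^2/16+C\cN$ on a set of measure at least $e^{-C\cN R}$. Hence, with $\PP^h$-probability at least $\frac12$, some site has $|y_x|^2\in[0.24R,0.26R]$.

By Lemma~\ref{le:laplace}, $\cV$ then comes within $1$ of its infimum at a point with $\ell^{3/2}|\varphi|^2\in[0.24R,0.26R]$, up to a negligible error. For such large fields \eqref{e:potential} forces $t=-(2+o(1))|\varphi|^2$. So $t(-R/2)$ lies in $[-0.6,-0.4]\cdot R\ell^{-3/2}$. By \eqref{e:slope}, $t(R/2)\ge0.3R\ell^{-3/2}$.

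By Lemmas~\ref{le:flow} and~\ref{le:converge}, the limit of $\mu_j$ as $\eps\to0$ is a continuous increasing function of $m$, and its range contains $[-R/2,R/2]$. We can therefore choose $m_-<m_+$ for which the limiting values of $t$ are
\[
t_\pm=c_\star^2/4\pm c_\star^2/1000\;.
\]

\paragraph{Step 3: the forbidden gap.}
Minimising \eqref{e:potential} over the sphere $|\varphi|=\rho$ gives
\[
\rho^2\Big((\rho-c_\star/2)^2+t-c_\star^2/4\Big)+O(h\rho^4)\;.
\]
For $m\in[m_-,m_+]$ and $\eps$ small, this exceeds its infimum by a positive constant for $\rho$ in a neighbourhood of $[c_\star/8,3c_\star/8]$. At $m=m_+$ the same is true in a neighbourhood of $[c_\star/8,\infty)$. At $m=m_-$ it is true in a neighbourhood of $[0,3c_\star/8]$.

Call a cube $z+[0,K]^3$ with $z\in\frac K3\Z^3$ \emph{pure} if the sites of $\ell\Z^3$ in its interior are all low or all high. This event depends only on the lattice variables in the cube, and reflections map it to the corresponding event in the reflected cube. On the torus of side $2K$, Lemma~\ref{le:laplace} and \eqref{e:compare} show that a cube is impure with $\PP^\eps$-probability at most $e^{-cK^3}$.

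Now let $\Lambda$ be any cubic torus with side in $2K\N$. Our cubes form $27$ tilings of it, and among any $n$ cubes at least $n/27$ belong to the same tiling. Since $D=CK$ is much smaller than $K^3$, Lemma~\ref{le:chess} gives
\begin{equation}\label{e:peierls}
\PP^\eps(n\text{ given cubes are impure})\le\exp(-cK^3n)\;.
\end{equation}
In the same way, a given site fails to be low at $m_+$, or fails to be high at $m_-$, with probability at most $e^{-cK^3}$. Letting $\eps\to0$ proves (2).

\paragraph{Step 4: Peierls' argument.}
Neighbouring cubes overlap, so two pure neighbours have the same type. Suppose that $x$ and $x'$ are not both low or both high. Then there is a set of impure cubes, connected when diagonal neighbours are allowed, which either contains or surrounds one of the two sites, or else has diameter comparable to the side of the torus. The number of connected sets of $n$ cubes through a given cube is at most $C^n$. By \eqref{e:peierls}, the total probability is at most $Ce^{-cK^3}$, uniformly in $\Lambda$, $x$ and $x'$. This is below $\theta$ for small $\alpha$, and letting $\eps\to0$ proves (1).

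Finally, $\nu_{\Lambda,m}(x\text{ is high})$ is continuous in $m$, being a locally uniform limit of continuous functions. By (2) it equals $\frac12$ at some $m_\Lambda\in[m_-,m_+]$. By Remark~\ref{rmk:infinite}, both $m_\Lambda$ and $\nu_{\Lambda,m_\Lambda}$ converge along some sequence $\Lambda\uparrow\R^3$. The events involved are closed, so the limit satisfies (1) and gives each type probability at least $\frac12-\theta$.

The limit is invariant under $\ell\Z^3$. If it were ergodic, the probability that $x$ is low and $x'$ is high would, on average over $x'$, be at least $(\frac12-\theta)^2>\theta$. This contradicts (1).
\end{proof}

\begin{thebibliography}{BCHZ26}\small

\bibitem[Bal82]{Bal82} T.~Balaban. (Higgs)$_{2,3}$ quantum fields in a finite volume. I, II. \emph{Comm. Math. Phys.} \textbf{85}, (1982), 603--626; \textbf{86}, (1982), 555--594.

\bibitem[Bal84]{Bal84} T.~Balaban. Propagators and renormalization transformations for lattice gauge theories. I. \emph{Comm. Math. Phys.} \textbf{95}, (1984), 17--40.

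\bibitem[Bal85a]{Bal85a} T.~Balaban. Averaging operations for lattice gauge theories. \emph{Comm. Math. Phys.} \textbf{98}, (1985), 17--51.

\bibitem[Bal85b]{Bal85b} T.~Balaban. Ultraviolet stability of three-dimensional lattice pure gauge field theories. \emph{Comm. Math. Phys.} \textbf{102}, (1985), 255--275.

\bibitem[BC24]{BC24} B.~Bringmann and S.~Cao. Global well-posedness of the stochastic Abelian-Higgs equations in two dimensions. arXiv:2403.16878.

\bibitem[BCHZ26]{BCHZ26} B.~Bringmann, S.~Cao, M.~Hairer and W.~Zhao. Construction of the 2D non-Abelian Yang--Mills--Higgs measure via stochastic quantisation. arXiv:2611.03640.

\bibitem[BFS79]{BFS79} D.~Brydges, J.~Fr\"ohlich and E.~Seiler. On the construction of quantized gauge fields. I. \emph{Ann. Physics} \textbf{121}, (1979), 227--284.

\bibitem[Bis09]{Bis09} M.~Biskup. Reflection positivity and phase transitions in lattice spin models. In \emph{Methods of Contemporary Mathematical Statistical Physics}, Lecture Notes in Math. \textbf{1970}, 1--86. Springer, 2009.

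\bibitem[BM88]{BM88} E.~Bierstone and P.~D. Milman. Semianalytic and subanalytic sets. \emph{Publ. Math. IH\'ES} \textbf{67}, (1988), 5--42.

\bibitem[CC24]{CC24} S.~Cao and S.~Chatterjee. A state space for 3D Euclidean Yang--Mills theories. \emph{Comm. Math. Phys.} \textbf{405}, (2024), no.~3.

\bibitem[CCHS24]{CCHS24} A.~Chandra, I.~Chevyrev, M.~Hairer and H.~Shen. Stochastic quantisation of Yang--Mills--Higgs in 3D. \emph{Invent. Math.} \textbf{237}, (2024), 541--696.

\bibitem[CW73]{CW73} S.~Coleman and E.~Weinberg. Radiative corrections as the origin of spontaneous symmetry breaking. \emph{Phys. Rev. D} \textbf{7}, (1973), 1888--1910.

\bibitem[FILS78]{FILS78} J.~Fr\"ohlich, R.~Israel, E.~H. Lieb and B.~Simon. Phase transitions and reflection positivity. I. \emph{Comm. Math. Phys.} \textbf{62}, (1978), 1--34.

\bibitem[FS83]{FS83} J.~Fr\"ohlich and T.~Spencer. Absence of diffusion in the Anderson tight binding model for large disorder or low energy. \emph{Comm. Math. Phys.} \textbf{88}, (1983), 151--184.

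\bibitem[GJS75]{GJS75} J.~Glimm, A.~Jaffe and T.~Spencer. Phase transitions for $\phi^4_2$ quantum fields. \emph{Comm. Math. Phys.} \textbf{45}, (1975), 203--216.

\bibitem[Gro83]{Gro83} L.~Gross. Convergence of $U(1)_3$ lattice gauge theory to its continuum limit. \emph{Comm. Math. Phys.} \textbf{92}, (1983), 137--162.

\bibitem[HLM74]{HLM74} B.~I. Halperin, T.~C. Lubensky and S.-K. Ma. First-order phase transitions in superconductors and smectic-A liquid crystals. \emph{Phys. Rev. Lett.} \textbf{32}, (1974), 292--295.

\bibitem[HZ25]{HZ25} M.~Hairer and W.~Zhao. Ergodicity of 2D singular stochastic Navier--Stokes equations. \emph{Probab. Math. Phys.} \textbf{6}, (2025).

\bibitem[Kin86]{Kin86} C.~King. The $U(1)$ Higgs model. I, II. \emph{Comm. Math. Phys.} \textbf{102}, (1986), 649--677; \textbf{103}, (1986), 323--349.

\bibitem[KL76]{KL76} D.~A. Kirzhnits and A.~D. Linde. Symmetry behavior in gauge theories. \emph{Ann. Physics} \textbf{101}, (1976), 195--238.

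\bibitem[KLRS96]{KLRS96} K.~Kajantie, M.~Laine, K.~Rummukainen and M.~Shaposhnikov. Is there a hot electroweak phase transition at $m_H\gtrsim m_W$? \emph{Phys. Rev. Lett.} \textbf{77}, (1996), 2887--2890.

\bibitem[KS82]{KS82} R.~Koteck\'y and S.~B. Shlosman. First-order phase transitions in large entropy lattice models. \emph{Comm. Math. Phys.} \textbf{83}, (1982), 493--515.

\end{thebibliography}
\end{document}
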